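# Local limits for split trees, and the exact convergence rate and left tail of Quicksort

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local limit theorem for the path length of every nondegenerate random split tree, a joint local limit theorem with the Wiener index, and an Edgeworth-type expansion. For Quicksort we show that the Kolmogorov distance and all Wasserstein distances to the limit are asymptotic to identified constants times $(\ln n)/n$. This settles the rate problem of Fill and Janson. We also determine the logarithmic asymptotics of the left tail of the Quicksort distribution. They contain a nonconstant periodic factor, so the formula predicted by Knessl and Szpankowski is false.

## 1. Introduction

### The model

We use Devroye's split trees [5]. Fix integers $b\ge2$, $s\ge1$, $0\le s_0\le s$ and $s_1\ge0$ with $bs_1\le s+1-s_0$. Fix a random probability vector $V=(V_1,\dots,V_b)$ with $\mathbb P(\max_iV_i=1)<1$.

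A node that receives $n\le s$ balls is a leaf. A node that receives $n>s$ balls keeps $s_0$ of them and draws an independent copy of $V$. Its children receive
$$(I_1,\dots,I_b)=(s_1,\dots,s_1)+\mathrm{Mult}(n-s_0-bs_1;V)$$
balls.

Start with $n$ balls at the root. The *path length* $P_n$ is the sum of their depths, and the *Wiener index* $W_n$ is the sum of their pairwise distances. Put
$$M_n=\mathbb EP_n,\qquad X_n=\frac{P_n-M_n}{n},\qquad \mu=-\sum_i\mathbb E\,V_i\ln V_i,\qquad B(v)=1+\frac1\mu\sum_iv_i\ln v_i .$$
The tree is *nondegenerate* if $B(V)$ is not almost surely zero. Examples are $m$-ary search trees, quadtrees and median-of-$(2k+1)$ trees. For $b=2$, $s=s_0=1$, $s_1=0$ and $V=(U,1-U)$ with $U$ uniform, $P_n$ is the number of comparisons made by Quicksort.

### Previous results

**Limit laws.** Régnier [17] and Rösler [18] proved the Quicksort limit law, and Neininger [15] treated the corresponding Wiener index. Munsonius [14] extended both results to splitters with a density and with mass near $1$, by proving $M_n=\mu^{-1}n\ln n+cn+o(n)$. Broutin and Holmgren [3] proved for all split trees that
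$$M_n=\mu^{-1}n\ln n+n\varpi(\ln n)+o(n). \tag{1}$$
Here $\varpi$ is continuous and has the lattice span of the $\ln V_i$ as a period; it is constant in the nonlattice case. They deduced that $X_n$ converges in law, with second moments, to the centred solution of
$$X\overset d=B(V)+\sum_iV_iX^{(i)}, \tag{2}$$
where the $X^{(i)}$ are independent copies of $X$, independent of $V$. We write $F$ for the distribution function of $X$ and $\sigma^2$ for its variance.

**Local limits.** The Quicksort limit has a smooth positive density [9], which is analytic by Zacharovas [19]. Leckey [13] gave smoothness criteria for more general fixed points. Bollobás, Fill and Riordan [2] proved the local limit theorem for Quicksort, with error $O(n^{-1/18}\ln n)$ in $n\mathbb P(P_n=k)$. I know of no local limit theorem for general split trees or for their Wiener index.

**Rates.** For Quicksort, Fill and Janson [10] placed the Kolmogorov distance between $c/n$ and $O(n^{-1/2+\varepsilon})$. They placed the Wasserstein distance $d_p$, $p\ge2$, between $c(\ln n)/n$ and $O(n^{-1/2})$, and reported that the latter rate was widely believed to be sharp. Neininger and Rüschendorf [16] found the order $(\ln n)/n$ for the Zolotarev metric $\zeta_3$, which uses smooth test functions.

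**The left tail.** Let $\gamma=(2-1/\ln2)^{-1}$. For Quicksort, Knessl and Szpankowski [12] derived nonrigorously that
$$F(-x)\sim c_1\exp(-c_2e^{\gamma x})\qquad(x\to\infty). \tag{3}$$
Janson [11] proved $e^{\gamma x+O(1)}\le-\ln F(-x)\le e^{\gamma x+\ln\ln x+O(1)}$. Fill and Hung [7] proved the same for the density, and asked in [8] whether the term $\ln\ln x$ can be removed.

### New results

Throughout, $\varepsilon_n=(\ln n)/n$ and $x_k=(k-M_n)/n$.

**Theorem 1.** Consider any nondegenerate split tree.

(a) $X$ has a real-analytic density $f$, and $n\mathbb P(P_n=k)=f(x_k)+o(1)$ uniformly in $k\in\mathbb Z$.

(b) Suppose also that $\sum_iV_i^2$ is not almost surely constant. Then $(X_n,(W_n-\mathbb EW_n)/n^2)$ has a limit law with a $C^\infty$ density $f_2$. With $y_w=(w-\mathbb EW_n)/n^2$,
$$n^3\,\mathbb P(P_n=k,\ W_n=w)=2f_2(x_k,y_w)+o(1)$$
uniformly over integers with $w\equiv(n+1)k \pmod 2$. All other pairs have probability zero. Let $f_W$ be the second marginal density. Then, uniformly in $w$, $n^2\mathbb P(W_n=w)$ equals $f_W(y_w)+o(1)$ for even $n$, and $2f_W(y_w)+o(1)$ for odd $n$ and even $w$.

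Put $N=N(n)=n+s_0/(b-1)$. For $0\le\alpha<1$, consider the condition
$$M_n=\mu^{-1}N\ln N+c_*N+O(n^\alpha)\quad\text{for some constant }c_*. \tag{H$_\alpha$}$$
Let $V^*$ be a size-biased component of $V$: given $V$, it equals $V_i$ with probability $V_i$.

**Theorem 2.** Consider a nondegenerate split tree. The estimates below are uniform in $k$ and $x$.

(a) If $V^*$ has a density, as it does in [14], then $(\mathrm H_\alpha)$ holds for some $\alpha\in(0,1)$.

(b) If $(\mathrm H_\alpha)$ holds with $\alpha\in(0,1)$, then $n\mathbb P(P_n=k)-f(x_k)$ and $\mathbb P(X_n\le x)-F(x)$ are $O(n^{\alpha-1})$.

(c) Suppose that $(\mathrm H_0)$ holds, that $\mathbb E|\ln V_i|<\infty$ for all $i$, and that $\operatorname{Var}P_n=\sigma^2n^2-2\tau n\ln n+O(n)$. Then
$$n\mathbb P(P_n=k)=f(x_k)-\tau\varepsilon_nf''(x_k)+O(1/n),$$
$$\mathbb P(X_n\le x)=F(x)-\tau\varepsilon_nf'(x)+O(1/n).$$

**Theorem 3.** For Quicksort, the expansions in Theorem 2(c) hold with $\tau=1$. Moreover,
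$$\sup_x|\mathbb P(X_n\le x)-F(x)|\sim\|f'\|_\infty\frac{\ln n}{n},\qquad d_p(X_n,X)\sim\Big\|\frac{f'(X)}{f(X)}\Big\|_p\frac{\ln n}{n}$$
for every $1\le p<\infty$. The constants are finite and positive.

In particular, the constant for $d_2$ is the square root of the Fisher information of $X$.

**Theorem 4.** For Quicksort there is a continuous, positive, **nonconstant** function $\Pi$, with period $2\ln2-1$, such that
$$-\ln F(-x)\sim-\ln f(-x)\sim\Pi(x)\,e^{\gamma x}\qquad(x\to\infty).$$

So the term $\ln\ln x$ can be removed, but (3) fails even after taking logarithms.

### Conventions

The positive constants $c,C$ may change from line to line. For $n>s$ we write $N_i=N(I_i)$. The definition of $N$ gives $\sum_iN_i=N$, and $N_i/N\to V_i$ in probability.

We use the Landau–Kolmogorov inequality, as in [7]. For sup norms on a half-line and $0<j<k$,
$$\|u^{(j)}\|\le C_k\|u\|^{1-j/k}\|u^{(k)}\|^{j/k}. \tag{LK}$$

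## 2. Proof of Theorem 1

Let $n_u$ be the number of balls received by node $u$, and put $S_n=\sum_{u\ne\mathrm{root}}n_u^2$. Counting the contribution of each edge gives
$$P_n=\sum_{u\ne\mathrm{root}}n_u,\qquad W_n=nP_n-S_n,\qquad S_n\equiv P_n\pmod2 .$$
Let $\varphi_n(\theta)$, $\theta\in\mathbb R^2$, be the characteristic function of $(P_n-M_n,S_n-\mathbb ES_n)$. Conditioning on the first split gives
$$|\varphi_n(\theta)|\le\mathbb E\prod_i|\varphi_{I_i}(\theta)|\qquad(n>s). \tag{4}$$

### 2.1 The joint limit

Let
$$T=n-s_0+\sum_iM_{I_i}-M_n,$$
so that $\mathbb ET=0$. Define $T_u$ in the same way at each internal node, and put $T_u=0$ elsewhere. Let $V^u$ be the split vector at $u$, and let $\pi_u$ be the product of the split components along the path to $u$. For fixed $u$, we have $n_u/n\to\pi_u$ in probability. By (1), also $T_u/n\to\pi_uB(V^u)$; see [3, Section 3].

The ratio $\sum_i\mathbb EI_i^2/n^2$ is below $1$ for each $n>s$ and tends to $\sum_i\mathbb EV_i^2<1$. Hence $\mathbb E\sum_{|u|=k}n_u^2\le\lambda^kn^2$ for some $\lambda<1$. It follows that the nodes below level $k$ contribute $O(\lambda^kn^2)$ to $\mathbb ES_n$. Since $\operatorname{Var}P_m=O(m^2)$, conditioning on the first $k$ levels also shows that $P_n-M_n-\sum_{|u|<k}T_u$ has second moment $O(\lambda^kn^2)$. Therefore
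$$(X_n,S_n/n^2)\xrightarrow{d}(X,S)=\Big(\sum_u\pi_uB(V^u),\ \sum_{u\neq\mathrm{root}}\pi_u^2\Big),$$
and the means converge. Jointly with (2), we have $S=\sum_iV_i^2(1+S^{(i)})$.

Nondegeneracy gives $\sigma^2>0$. Suppose that $S=a_0+a_1X$ almost surely. Substituting the two recursions and taking the conditional variance given $V$ yields $a_1^2\sum_i(V_i-V_i^2)^2=0$. So $a_1=0$, and then $\sum_iV_i^2$ is constant. Thus in case (b) the covariance matrix of $(X,S)$ is nonsingular.

### 2.2 The lattice

Let $\Gamma$ be the lattice generated by $(2\pi,0)$ and $(\pi,\pi)$. It is dual to $\{(k,l)\in\mathbb Z^2:k\equiv l \bmod 2\}$, so $|\varphi_n|$ is $\Gamma$-periodic.

**Lemma 5.** There is $n_0\ge1$ such that $|\varphi_n(\theta)|<1$ whenever $n\ge n_0$ and $\theta\notin\Gamma$.

*Proof.* After relabelling, $\mathbb P(V_1V_2>0)>0$. So every split $(j,k,s_1,\dots,s_1)$ with $j,k\ge s_1$ and total $n-s_0$ has positive probability.

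Let $L_n\subset\mathbb Z^2$ be the group generated by the differences of possible values of $(P_n,S_n)$. It is trivial for $n\le s$. If $m$ is a possible size of a root subtree, then $L_m\subset L_n$. Hence each $L_m$ lies in $L_n$ for all large $n$. Subgroups of $\mathbb Z^2$ are finitely generated, so there is $n_0$ such that $L_n$ contains every $L_m$ once $n\ge n_0$.

Suppose $|\varphi_n(\theta)|=1$ for one such $n$. Then for every $m$, the variable $\theta_1P_m+\theta_2S_m$ equals a constant $a_m$ modulo $2\pi$. Put $e_m=a_m+\theta_1m+\theta_2m^2$. The splits above, for a tree of size $m$, give $a_m\equiv e_j+e_k+(b-2)e_{s_1}$. Increasing $j$ and $m$ by one gives
$$a_{m+1}-a_m\equiv e_{j+1}-e_j$$
for every $j\ge s_1$ and all sufficiently large $m$. All these increments therefore have one common value. So $\theta_1+(2m+1)\theta_2\equiv0$ for large $m$, which means $\theta\in\Gamma$. ∎

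### 2.3 Fourier decay

As in [2], the smoothing comes from many independent subtrees of a suitable size. We capture it by a single weight. For $r\ge1$ and $\kappa,\nu>0$, define
$$h(x)=\begin{cases}1,&x<r,\\ e^{-\kappa-\nu x/r},&x\ge r.\end{cases}$$

**Lemma 6.** There is a constant $K$, depending only on the model, with the following property. For each $\kappa>0$ and all sufficiently small $\nu>0$, there is $\lambda<1$ such that, for every $r\ge1$,
$$\mathbb E\prod_ih(N_i)\le\lambda h(N)\qquad\text{whenever }N\ge Kr .$$

*Proof.* The second largest component of $V$ is positive with positive probability. By the law of large numbers, we can choose $K\ge b$ and $p>0$ so that $N\ge Kr$ implies $n>s$ and $\mathbb P(J\ge2)\ge p$, where $J=\#\{i:N_i\ge r\}$.

We always have $J\ge1$, and the $N_i$ smaller than $r$ sum to at most $br$. Hence $\prod_ih(N_i)\le h(N)e^{\nu b-\kappa(J-1)}$. Take $\lambda=e^{\nu b}(1-p+pe^{-\kappa})$. ∎

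In case (a), let $\Theta=[-\pi,\pi]\times\{0\}$ and consider only frequencies with second coordinate zero. In case (b), let $\Theta=[-\pi,\pi]\times[-\pi/2,\pi/2]$, a fundamental domain for $\Gamma$. Put $\|\theta\|=\max(|\theta_1|,|\theta_2|^{1/2})$.

Let $\varphi$ be the characteristic function of $(X,S-\mathbb ES)$. By §2.1 there is $\delta>0$ such that $|\varphi(t)|<1$ for $0<\|t\|\le K\delta$. For $\theta\in\Theta\setminus\{0\}$, use the weight $h$ with
$$r=r_\theta=\max\big(N(n_0),\ \delta/\|\theta\|\big).$$

**Proposition 7.** If $\kappa$ and then $\nu$ are chosen sufficiently small, then for all $n$ and all $\theta\in\Theta\setminus\{0\}$,
$$|\varphi_n(\theta)|\le h(N)\le Ce^{-cN\|\theta\|}. \tag{5}$$

*Proof.* The second inequality holds because $r_\theta\le C/\|\theta\|$.

We claim that $|\varphi_n(\theta)|$ is bounded away from $1$ over all pairs with $r_\theta\le N\le Kr_\theta$. For fixed $n$, these pairs satisfy $n\ge n_0$ and $\|\theta\|\ge\delta/N$, so Lemma 5 and compactness apply. For large $n$ they satisfy $\delta\le N\|\theta\|\le K\delta$. The claim then follows from the locally uniform convergence $\varphi_n(t_1/N,t_2/N^2)\to\varphi(t)$.

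Thus the first inequality holds for $N\le Kr_\theta$ once $\kappa+\nu K$ is small. Suppose it first fails at $n$, and put $A=|\varphi_n(\theta)|/h(N)>1$. At most one $I_i$ equals $n$, and the others are smaller. So (4) and Lemma 6 give $A\le\lambda A$, a contradiction. ∎

### 2.4 Inversion

Passing to the limit in (5) gives $|\varphi(t)|\le Ce^{-c\|t\|}$. This proves that $f$ is analytic and that $f_2$ is smooth.

Apply Fourier inversion over $\Theta$ and substitute $\theta=(t_1/n,t_2/n^2)$. By (5), dominated convergence applies. This proves (a). In (b), the prefactor in the lattice inversion formula is $1/(2\pi^2)$, twice that for densities. The change of variables $W_n=nP_n-S_n$ then gives the joint statement.

The characteristic function of $W_n-\mathbb EW_n$ is $\varphi_n(n\theta,-\theta)$. For $|\theta|\le\pi/2$, its modulus is at most $Ce^{-cn\sqrt{|\theta|}}$. If $n$ is odd, then $W_n$ is even, and we invert over this interval.

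If $n$ is even, we must also consider $\theta=\pi+\eta$ with $|\eta|\le\pi/2$. Modulo $\Gamma$, the frequency is $(\pi+n\eta,-\eta)$. Treating $|\eta|\le1/n$ and $|\eta|>1/n$ separately, we see that its representative in $\Theta$ has $\|\cdot\|\ge n^{-1/2}$. This range therefore contributes $O(e^{-c\sqrt n})$. Theorem 1 follows. ∎

## 3. Proof of Theorem 2

### 3.1 The mean

For $n>s$ we have $M_n=n-s_0+\sum_i\mathbb EM_{I_i}$. Adding one multinomial trial shows that $g_n=M_{n+1}-M_n$ satisfies $g_n=1+\mathbb E\sum_iV_ig_{I_i}$. Since
$$\mathbb E\sum_iV_i\Big(\frac{1+I_i}{1+n}\Big)^{1/4}\to\sum_i\mathbb EV_i^{5/4}<1,$$
considering $\max_{m\le n}|g_m|/(1+m)^{1/4}$ gives $g_n=O(n^{1/4})$.

Define $M(x)$ by linear interpolation from $M(N(n))=M_n$, with $M=0$ on $[0,N(0)]$. When $N=x+O(1)$ we have $\mathbb E|N_i-xV_i|=O(\sqrt x)$. Hence
$$M(x)=x+\sum_i\mathbb EM(xV_i)+O(x^{3/4})\qquad(x\ge1).$$
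The function $\mu^{-1}x\ln x$ satisfies this relation with no error term. So $H(y)=(e^{-y}M(e^y)-y/\mu)\mathbf 1_{y\ge0}$ solves the renewal equation
$$H(y)=\mathbb EH(y+\ln V^*)+z(y)\quad(y\ge0),\qquad z(y)=O(e^{-y/4}).$$

The step $-\ln V^*$ has a density. It also has an exponential moment, because $\mathbb E(1/V^*)\le b$. For such a step and an exponentially decaying $z$, the locally bounded solution converges to a constant exponentially fast [1, Theorem VII.2.10]. This proves (a).

### 3.2 A stability lemma

From now on $\varphi_n(\theta)=\mathbb Ee^{i\theta(P_n-M_n)}$, $\varphi(t)=\mathbb Ee^{itX}$ and $t=N\theta$. Put $\chi_n=\max(|\varphi_n(\theta)|,|\varphi(N\theta)|)$. Let $\rho_\beta(x)=x^\beta$ for $\beta>1$, and $\rho_1(x)=x\ln(e+x)$.

**Lemma 8.** Fix $\beta\ge1$ and $c_0>0$, and let $0<|\theta|\le\pi$. Suppose that numbers $u_n\ge0$ satisfy
$$u_n\le\mathbf 1_{n>s}\,\mathbb E\sum_iu_{I_i}\prod_{j\ne i}\chi_{I_j}+N^\beta e^{-c_0N|\theta|}\qquad(n\ge0).$$
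Then $u_n\le C\rho_\beta(N)e^{-cN|\theta|}$, with constants independent of $n$ and $\theta$.

*Proof.* If $N=0$ then $u_n=0$, and we omit that index from the maxima below.

We have $\sum_i\rho_\beta(N_i)\le\rho_\beta(N)$, with strict inequality if two of the $N_i$ are positive. That event has positive probability for each $n>s$. Using $N_i/N\to V_i$ for large $n$, we obtain
$$\rho_\beta(N)-\mathbb E\sum_i\rho_\beta(N_i)\ge cN^\beta\qquad(n>s).$$
Apply the hypothesis, with $\chi\le1$, at an index attaining $\max_{m\le n}u_m/\rho_\beta(N(m))$. This gives $u_n\le C\rho_\beta(N)$.

Since $X$ has a density and $\varphi$ decays exponentially, $|\varphi(t)|\le e^{-c|t|}$ for $|t|\ge\delta$. Also $1/r_\theta\le|\theta|/\delta$. We can therefore choose $\kappa,\nu$ in Proposition 7 so that $\chi_n\le h(N)$ and $e^{-c_0N|\theta|}\le Ch(N)$.

Let $A=\max_{m\le n}u_m/(\rho_\beta h)(N(m))$. If the maximum is attained where $N(m)\le Kr_\theta$, the bound already proved gives $A\le C$. Otherwise Lemma 6 gives $A\le\lambda A+C$. In both cases $A$ is bounded, and (5) finishes the proof. ∎

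### 3.3 The error in one split

We first note that $X$ has an exponential moment, by Rösler's argument [18]. For large $A$ and small $|\lambda|$, Taylor's formula gives $\mathbb E\exp(\lambda B(V)+A\lambda^2\sum_iV_i^2)\le e^{A\lambda^2}$. Induction over the levels in the series for $X$, followed by Fatou's lemma, gives $\mathbb Ee^{\lambda X}\le e^{A\lambda^2}$.

So $\varphi$ is analytic near some closed disc $\{|t|\le t_0\}$. Let $\mathcal R$ be the union of this disc and the real line. By (LK), $\varphi,\varphi',\varphi''$ are $O(e^{-c|t|})$ on $\mathcal R$. Also by (LK), $f$ and its derivatives decay exponentially.

For $n>s$, put
$$\Psi=e^{i\theta T}\prod_i\varphi(N_i\theta),\qquad R_n=\mathbb E\Psi-\varphi(t).$$

**Lemma 9.** Under the hypotheses of (b), or those of (c) with $\alpha=0$, we have $|R_n|\le CN^{\alpha-1}e^{-c|t|}$ for $t\in\mathcal R$.

*Proof.* Let $G(w)=e^{itB(w)}\prod_i\varphi(tw_i)$. By (2), $\mathbb EG(V)=\varphi(t)$. On the simplex, absorbing powers of $t$ into the exponential, we have
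$$|G|\le Ce^{-c|t|},\qquad|\partial_iG|\le Ce^{-c|t|}(1+|\ln w_i|),\qquad|\partial_i\partial_jG|\le\frac{Ce^{-c|t|}}{\sqrt{w_iw_j}}.$$

Put $\xi_i=N_i/N$. By $(\mathrm H_\alpha)$, $T=NB(\xi)+O(N^\alpha)$ deterministically. Therefore $|\Psi-G(\xi)|\le CN^{\alpha-1}e^{-c|t|}$.

Let $\bar\xi=\mathbb E[\xi\mid V]$. Then $|\bar\xi_i-V_i|\le C/N$ and $\operatorname{Var}(\xi_i\mid V)\le\bar\xi_i/N$. Coordinates with $\bar\xi_i=0$ have $\xi_i=0$ and can be omitted.

Apply Taylor's formula along $w=\bar\xi+v(\xi-\bar\xi)$, $0\le v<1$, where $w_i\ge(1-v)\bar\xi_i$. The factor $1-v$ in the integral remainder cancels the singularity of the second derivatives. The remainder is thus at most
$$Ce^{-c|t|}\sum_i(\xi_i-\bar\xi_i)^2/\bar\xi_i .$$
The linear term has conditional mean zero. Hence $|\mathbb E[G(\xi)\mid V]-G(\bar\xi)|\le Ce^{-c|t|}/N$.

Finally, integrate the first derivatives along the segment from $V$ to $\bar\xi$. On it, both $w_i\ge(1-v)V_i$ and $w_i\ge\min(v,1-v)|\bar\xi_i-V_i|$. This gives
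$$|G(\bar\xi)-G(V)|\le\frac{Ce^{-c|t|}}N\sum_i\big(1+\min(|\ln V_i|,\ln N)\big).$$
Under either set of hypotheses, the expectation of the right side is $O(N^{\alpha-1}e^{-c|t|})$. ∎

### 3.4 First order

Since $\mathbb ET=\mathbb EX=0$, the function $R_n$ has a double zero at $t=0$. Lemma 9 and the Schwarz lemma give, for real $t$,
$$|R_n|\le C\theta^2N^{1+\alpha}e^{-c|t|}. \tag{6}$$

Let $\Delta_n=\varphi_n(\theta)-\varphi(N\theta)$. For $n\le s$ we have $\Delta_n=O(\theta^2N^2)$. For $n>s$,
$$\Delta_n=R_n+\mathbb E\Big[e^{i\theta T}\Big(\prod_i\varphi_{I_i}(\theta)-\prod_i\varphi(N_i\theta)\Big)\Big]. \tag{7}$$
Telescope the difference of products, and apply Lemma 8 with $\beta=1+\alpha$ to $|\Delta_n|/(C\theta^2)$. We obtain
$$|\Delta_n|\le C\theta^2\rho_{1+\alpha}(N)e^{-c|t|}\qquad(|\theta|\le\pi). \tag{8}$$

### 3.5 Second order

Assume the hypotheses of (c), and put
$$v_n=\operatorname{Var}P_n-\sigma^2N^2,\qquad\zeta=\sum_iv_{I_i}-v_n,\qquad D_n=\Delta_n+\tfrac12v_n\theta^2\varphi(N\theta).$$
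We have $v_n=-2\tau N\ln N+O(1+N)$ and $\sum_iN_i=N$. So $\zeta=O(N)$ deterministically.

In (7), write $\varphi_{I_i}(\theta)=\varphi(N_i\theta)+\Delta_{I_i}$ and expand. Let $E_n$ be the contribution of the terms with at least two factors $\Delta$. Rearranging gives
$$D_n=\mathbb E\Big[e^{i\theta T}\sum_iD_{I_i}\prod_{j\ne i}\varphi(N_j\theta)\Big]+\Big(R_n-\tfrac12\theta^2\,\mathbb E[\zeta\Psi]\Big)-\tfrac12\theta^2v_nR_n+E_n .$$

By (6) and (8), the last two terms are $O(\theta^4N^2(\ln N)^2e^{-c|t|})$. Since $|\theta|(\ln N)^2\le C|t|$, they are $O(|\theta|^3N^2e^{-c|t|})$ after decreasing $c$.

The middle term is $O(N^{-1}e^{-c|t|})$ on $\mathcal R$. The variance recursion $\operatorname{Var}P_n=\mathbb ET^2+\sum_i\mathbb E[\sigma^2N_i^2+v_{I_i}]$ shows that the coefficient of $\theta^2$ in $R_n$ is
$$-\tfrac12\Big(\mathbb ET^2+\sigma^2\sum_i\mathbb EN_i^2-\sigma^2N^2\Big)=\tfrac12\mathbb E\zeta .$$
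So the middle term has a triple zero at $0$. By the Schwarz lemma, it too is $O(|\theta|^3N^2e^{-c|t|})$.

For $n\le s$, Taylor's formula gives $D_n=O(|\theta|^3N^3)$. Lemma 8 with $\beta=2$ now yields $|D_n|\le C|\theta|^3N^2e^{-c|t|}$. Consequently
$$\varphi_n(t/N)=\varphi(t)(1+\tau\varepsilon_nt^2)+O(n^{-1}t^2e^{-c|t|})\qquad(|t|\le\pi N). \tag{9}$$

To finish, use the inversion formula
$$N\,\mathbb P(P_n=k)=\frac1{2\pi}\int_{-\pi N}^{\pi N}\varphi_n(t/N)\,e^{-it(k-M_n)/N}\,dt .$$
For distribution functions, use Esseen's smoothing inequality with cutoff $\pi N$, which adds an error $O(1/N)$. Then (8) gives (b) and (9) gives (c), with normalisation $N$ in place of $n$. Changing the normalisation costs $O(1/n)$, by the decay of $f$ and its derivatives. ∎

## 4. Proof of Theorem 3

For the rest of the paper we consider Quicksort. Here $N=n+1$, $\mu=\frac12$, and we write $B(u)=1+2u\ln u+2(1-u)\ln(1-u)$. The classical formulas, recalled in [10], give
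$$M_n=2N\ln N+c_*N+O(1),\qquad\operatorname{Var}P_n=\sigma^2n^2-2n\ln n+O(n).$$
So Theorem 2(c) applies with $\tau=1$, and the assertion about the Kolmogorov distance follows.

For $d_p$ we need relative errors in the tails. Recall that $f>0$ everywhere [9] and that $X$ has all exponential moments [18]. Put $Q(x)=\min(F(x),1-F(x))$.

**Lemma 10.** For every $\epsilon>0$ and all $x$,
$$\frac{c\,Q(x)}{\ln(1/Q(x))}\le f(x)\le C_\epsilon Q(x)^{1-\epsilon}.$$

*Proof.* The upper bound is (LK), applied to $F$ on $(-\infty,x]$ and to $1-F$ on $[x,\infty)$.

For the lower bound, let $X',X''$ be independent copies of $X$, and put $Z(u)=uX'+(1-u)X''+B(u)$. This function is strictly convex, its maximum is $1+\max(X',X'')$, and $Z(U)\overset d=X$. For almost every $x$,
$$f(x)=\mathbb E\sum_{u:\,Z(u)=x}|Z'(u)|^{-1}.$$
A root exists with probability at least $F(x)-F(x-1)^2\ge Q(x)/2$.

Let $L\ge2$. The event $\max(|X'|,|X''|)>L$ has probability $O(e^{-L})$. Outside it, a root within $e^{-L}$ of $0$ or $1$ forces $X'$ or $X''$ to lie within $CLe^{-L}$ of $x-1$. This has probability $O(Le^{-L})$, because $f$ is bounded.

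Take $L=C\ln(1/Q(x))$ with $C$ large. Then with probability at least $Q(x)/4$, there is a root at which
$$|Z'(u)|=\Big|X'-X''+2\ln\frac u{1-u}\Big|\le4L .$$
So $f(x)\ge Q(x)/(16L)$ almost everywhere, and everywhere by continuity. ∎

The upper bound shows that $Q^\epsilon$ is Lipschitz for each $\epsilon>0$. Hence, for each fixed $A$,
$$Q(x')\sim Q(x)\quad\text{uniformly for }Q(x)\ge n^{-A},\ |x'-x|\le n^{-1/3}. \tag{10}$$

**A coupling.** Grow the binary search tree by successive insertions. Then $Y_n=(P_n-M_n)/N$ is Régnier's martingale [17], and we take $X$ to be its limit. Its $j$th increment is the $j$th insertion depth, minus its conditional mean, divided by $j+1$.

That depth is distributed as a sum of independent Bernoulli variables with means $2/i$, $2\le i\le j$ [6]. So the increment has $L^q$ norm $O(\sqrt{\ln j}/j)$. Burkholder's inequality gives $\|X-Y_n\|_q=O(\varepsilon_n^{1/2})$ for every $q<\infty$.

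Let $\Xi$ be an independent symmetric variable whose characteristic function is smooth and supported in $[-\pi,\pi]$. Put $Z_n=Y_n+\Xi/N$, and let $G_n$ be its distribution function. Since $d_p(X_n,Z_n)=O(1/n)$, it suffices to treat $Z_n$.

The characteristic function of $Z_n$ satisfies the expansion (9) for all real $t$. So, for every $j\ge0$,
$$\|(G_n-F+\varepsilon_nf')^{(j)}\|_\infty=O(1/n). \tag{11}$$

**Lemma 11.** For all $A,\epsilon>0$, we have $|G_n(x)-F(x)|\le C\varepsilon_nQ(x)^{1-\epsilon}$ whenever $Q(x)\ge n^{-A}$.

*Proof.* Assume $F(x)\le\frac12$; the other case follows by reflection. Put
$$J(z)=\tfrac12\,\mathbb E\big[(z-Z_n)_+^2-(z-X)_+^2\big],$$
so that $J''=G_n-F$. Expand both squares about $Y_n$. The linear terms vanish in expectation, because $X-Y_n$ and $Z_n-Y_n$ have conditional mean zero given $Y_n$. For $z\le x$ this gives
$$|J(z)|\le\mathbb E\big[\big((X-Y_n)^2+(Z_n-Y_n)^2\big)\mathbf 1\{\min(X,Y_n,Z_n)\le x\}\big].$$

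By the moment bounds and (10), the event in this formula has probability at most $F(x+n^{-1/3})+O(n^{-A})\le CF(x)$. Hölder's inequality gives $\sup_{z\le x}|J(z)|\le C\varepsilon_nF(x)^{1-\epsilon/2}$.

By (11), $\|J^{(k)}\|_\infty=O(\varepsilon_n)$ for each $k\ge2$. Now apply (LK) on $(-\infty,x]$ with $j=2$ and $k$ large. ∎

We have $d_p(Z_n,X)^p=\int_0^1|G_n^{-1}(u)-F^{-1}(u)|^p\,du$. Take $A=4p$ and $\epsilon=1/(20p)$. The $2p$th moments are bounded, so by Cauchy–Schwarz the range $\min(u,1-u)<n^{-A}$ contributes $O(n^{-2p})=o(\varepsilon_n^p)$.

For the remaining $u$, put $x=F^{-1}(u)$ and $\ell=K_1\varepsilon_nQ(x)^{-2\epsilon}$, where $K_1$ is a constant. For large $n$ we have $\ell\le n^{-1/3}$. Lemma 10 and (10) then give
$$|F(x\pm\ell)-u|\ge cK_1\varepsilon_nQ(x)^{1-\epsilon}.$$
By Lemma 11, applied with $A+1$, this exceeds $|G_n-F|(x\pm\ell)$ if $K_1$ is large. Hence
$$|G_n^{-1}(u)-F^{-1}(u)|\le K_1\varepsilon_n\min(u,1-u)^{-2\epsilon}.$$
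The function $\min(u,1-u)^{-2\epsilon}$ lies in $L^p(0,1)$.

For fixed $u$, (11) gives $(G_n^{-1}(u)-x)/\varepsilon_n\to f'(x)/f(x)$. Dominated convergence proves the asymptotic formula for $d_p$ and the finiteness of its constant. The constant is positive because $f$ is not constant. ∎

## 5. Proof of Theorem 4

We transform (2) into a delay differential equation, whose growth rate determines $\Pi$. If $\Pi$ were constant, the logarithmic derivative of the solution would have an imaginary period. This is impossible for the Laplace transform of a positive function.

### 5.1 A delay equation

Put
$$g(t)=t^{-2t}\,\mathbb Ee^{-tX},\qquad y(z)=\int_0^\infty g(t)e^{zt}\,dt .$$
Janson [11, Lemma 5.1] proved that $\mathbb Ee^{-tX}\le\exp(\gamma^{-1}t\ln t+Ct+1)$ for $t>0$. Since $\gamma^{-1}<2$, the function $y$ is entire.

Equation (2) becomes $te^tg(t)=\int_0^tg(u)g(t-u)\,du$. Therefore
$$y'(z)=y(z-1)^2 .$$
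Zacharovas [19] used the analogous transform of the characteristic function.

Define the meromorphic functions $m=y'/y$ and $q=m'/m^2$. Write $m_-(z)=m(z-1)$ and $q_-(z)=q(z-1)$. Differentiating gives
$$\frac{m'}m=2m_--m,\qquad m=\frac{2m_-}{1+q},\qquad q'=m_-\big[(1+q)q_--2q\big]. \tag{12}$$

**Lemma 12.** For some $r>0$, the limit $\lambda(z)=\lim_{k\to\infty}2^{-k}m(z+k)$ exists uniformly on compact subsets of the strip $|\operatorname{Im}z|\le r$. It is analytic inside the strip and positive on $\mathbb R$, and $\lambda(z+1)=2\lambda(z)$.

*Proof. The real axis.* For real $x$, the numbers $m(x)$ and $m'(x)$ are the mean and variance of the density proportional to $g(t)e^{xt}$. So $m$ is positive and strictly increasing, and (12) gives $0<q<1$.

Choose $q_1$ with $\max_{[-1,0]}q<q_1<1$. Then choose $\eta>0$ so small that $m(-1)\big(2-(1+q_1)e^\eta\big)>\eta$. We claim that $q(x)<q_1e^{-\eta x}$ for $x\ge-1$.

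A first point of equality would have $x>0$, $q'\ge-\eta q$ and $q_-\le e^\eta q$. But then (12) gives
$$q'\le-m_-\,q\,\big(2-(1+q_1)e^\eta\big)<-\eta q,$$
a contradiction. So $q(x)\to0$, and by (12), $m(x)\to\infty$.

*A strip.* By continuity, we can choose $x_0$ and $r>0$ such that on the rectangle $[x_0-1,x_0]+i[-r,r]$ the function $m$ is finite and
$$|m|>1,\qquad|\arg m|<0.1,\qquad|q|<0.01 .$$
Let $\beta(x)=0.01\,(3/4)^{x-x_0}$ and fix $|v|\le r$. We claim that at every $z=x+iv$ with $x\ge x_0-1$, the value $m(z)$ is finite and nonzero and $|q(z)|<\beta(x)$.

Suppose $z$ is the first point of failure on this line. Then $x>x_0$. Letting the argument tend to $z$ from the left in $m=2m_-/(1+q)$ shows that $m(z)$ is finite and nonzero. So $|q(z)|=\beta(x)$.

Iterating the same identity back to the rectangle gives $|m_-|\ge1$ and
$$|\arg m_-|\le0.1+\sum_{j\ge0}\arcsin\big(0.01\,(3/4)^j\big)<0.15 .$$
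Also $|q_-|\le\frac43\beta(x)$. By (12),
$$\frac{d}{dx}|q|\le|m_-|\,\beta(x)\Big(1.01\cdot\frac43-2\cos0.15\Big)<-\frac12\beta(x)<\beta'(x).$$
This is impossible at a first point of equality, so the claim holds.

Thus $\prod_j(1+q(z+j))^{-1}$ converges uniformly on the half-strip, to a nonzero limit. The lemma follows from the second identity in (12). ∎

Put $\Lambda(x)=\int_{-\infty}^x\lambda(u)\,du$. Then $\Lambda$ is smooth and $\Lambda(x)\asymp2^x$. Since $m(x)\sim\lambda(x)$ as $x\to\infty$,
$$2^{-k}\ln y(x+k)\to\Lambda(x). \tag{13}$$

### 5.2 The tail

We have $y(x)=\mathbb E\,\mathcal K(x-X)$, where $\mathcal K(v)=\int_0^\infty t^{-2t}e^{vt}\,dt$ is increasing. Laplace's method gives $\ln\mathcal K(v)\sim2e^{v/2-1}$ as $v\to\infty$. Put $R=2e^{-1-X/2}$. Then, for every $\epsilon>0$ and all $x$,
$$y(x-\epsilon)/C_\epsilon\le\mathbb E\exp(e^{x/2}R)\le y(x+\epsilon)+C_\epsilon .$$
Together with (13), this gives
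$$2^{-k}\ln\mathbb E\exp(pe^{k/2}R)\to A(p):=\begin{cases}\Lambda(2\ln p),&p>0,\\0,&p\le0.\end{cases}$$
For $p\le0$ we used Jensen's inequality and $e^{1/2}<2$.

For $p>0$ we have $A(p)\asymp p^{2\ln2}$, and $2\ln2>1$. So the convex function $A$ is differentiable on all of $\mathbb R$. Its Legendre transform $A^*$ is finite, positive, continuous and increasing on $(0,\infty)$. The Gärtner–Ellis theorem [4, Theorem 2.3.6] gives
$$-2^{-k}\ln\mathbb P\big(2^{-k}e^{k/2}R\ge w\big)\to A^*(w)\qquad(w>0).$$

Put $a=2\ln2-1$ and take $w=2e^{x/2-1}$. The last display becomes
$$-2^{-k}\ln F(-x-ka)\to I(x):=A^*(2e^{x/2-1}).$$
Shifting $k$ shows that $I(x+a)=2I(x)$. The convergence is uniform on $[0,a]$, since the functions are monotone and the limit is continuous. Hence $-\ln F(-x)\sim I(x)$.

As $e^{\gamma a}=2$, the function $\Pi(x)=e^{-\gamma x}I(x)$ is positive, continuous and $a$-periodic. Lemma 10 gives $\ln f(-x)\sim\ln F(-x)$.

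### 5.3 The periodic factor is not constant

Suppose that $\Pi$ is constant. Then $A^*(w)$ is a constant multiple of $w^{2\gamma}$ for $w\ge0$. By Legendre duality, $A(p)$ is a constant multiple of $p^{2\gamma/(2\gamma-1)}=p^{2\ln2}$ for $p>0$. So $\Lambda$ is a multiple of $2^x$. By analytic continuation, $\lambda(z)=m_0(z):=c_02^z$ on the strip, for some $c_0>0$.

The function $m_0$ has period $i\omega$, where $\omega=2\pi/\ln2$. By (12), $m$ is a fixed point of the operator
$$(\mathcal Su)(z)=\frac12\Big(u(z+1)+\frac{u'(z+1)}{u(z+1)}\Big).$$
For any two functions $u,w$,
$$(\mathcal Su-\mathcal Sw)(z)=\frac12\Big[(u-w)+\frac{(u-w)'}u-\frac{u-w}u\cdot\frac{w'}w\Big](z+1). \tag{14}$$

*A periodic fixed point.* Let $\mathbb H=\{\operatorname{Re}z>x_1\}$ with $x_1$ large. Consider the analytic, $i\omega$-periodic functions $u$ on $\mathbb H$ with $|u-m_0|\le2$. They form a complete metric space under the sup distance.

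For $z\in\mathbb H$, Cauchy's estimate gives $|(u-m_0)'(z+1)|\le2$. Since $m_0'/m_0=\ln2<1$ and $x_1$ is large, it follows that $|u'/u|(z+1)\le1$. Hence $|\mathcal Su-m_0|\le3/2$, so $\mathcal S$ preserves the space. By (14) and Cauchy's estimate, its Lipschitz constant is at most $\frac12+O(2^{-x_1})<1$. Let $m_*$ be its fixed point.

*It coincides with $m$.* Let $\mathbb D_k$ be the disc with centre $k$ and radius $r(1-1/k)$, and put $e_k=\sup_{\mathbb D_k}|m-m_*|$. Lemma 12 and $\lambda=m_0$ give $e_k=o(2^k)$. They also give $|m|\ge c2^k$ on $\mathbb D_k$ for large $k$.

For $z\in\mathbb D_k$, Cauchy's estimate gives $|(m-m_*)'(z+1)|\le k(k+1)e_{k+1}/r$. Apply (14) with $u=m$ and $w=m_*$ to get
$$2^{-k}e_k\le(1+Ck^22^{-k})\,2^{-(k+1)}e_{k+1}.$$
The product $\prod_k(1+Ck^22^{-k})$ converges, and $2^{-k}e_k\to0$. Therefore $e_k=0$ for large $k$. By the identity theorem, $y'=m_*y$ throughout $\mathbb H$.

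*The contradiction.* The functions $y(z)$ and $y(z+i\omega)$ solve the same first-order linear equation on $\mathbb H$. So $y(z+i\omega)=c_1y(z)$ for some constant $c_1$, first on $\mathbb H$ and then for all $z$. In other words,
$$\int_0^\infty g(t)\,(e^{i\omega t}-c_1)\,e^{zt}\,dt=0\qquad\text{for all }z .$$
Uniqueness of Laplace transforms and $g>0$ force $e^{i\omega t}=c_1$ for almost every $t>0$. This is false, so $\Pi$ is not constant. ∎

## References

1. S. Asmussen, *Applied Probability and Queues*, 2nd ed., Springer, 2003.
2. B. Bollobás, J. A. Fill and O. Riordan, A local limit theorem for Quicksort key comparisons via multi-round smoothing, arXiv:1701.04365.
3. N. Broutin and C. Holmgren, The total path length of split trees, *Ann. Appl. Probab.* 22 (2012), 1745–1777.
4. A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
5. L. Devroye, Universal limit laws for depths in random trees, *SIAM J. Comput.* 28 (1999), 409–432.
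6. L. Devroye, Applications of the theory of records in the study of random trees, *Acta Inform.* 26 (1988).
7. J. A. Fill and W.-C. Hung, On the tails of the limiting QuickSort density, arXiv:1808.00643.
8. J. A. Fill and W.-C. Hung, QuickSort: improved right-tail asymptotics for the limiting distribution, and large deviations, arXiv:1903.07775.
9. J. A. Fill and S. Janson, Smoothness and decay properties of the limiting Quicksort density function, arXiv:math/0005235.
10. J. A. Fill and S. Janson, Quicksort asymptotics, *J. Algorithms* 44 (2002); arXiv:math/0105248.
11. S. Janson, On the tails of the limiting Quicksort distribution, *Electron. Commun. Probab.* 20 (2015), no. 81.
12. C. Knessl and W. Szpankowski, Quicksort algorithm again revisited, *Discrete Math. Theor. Comput. Sci.* 3 (1999), 43–64.
13. K. Leckey, On densities for solutions to stochastic fixed point equations, arXiv:1604.05787.
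14. G. O. Munsonius, On the asymptotic internal path length and the asymptotic Wiener index of random split trees, arXiv:1101.2570.
15. R. Neininger, The Wiener index of random trees, *Combin. Probab. Comput.* 11 (2002).
16. R. Neininger and L. Rüschendorf, Rates of convergence for Quicksort, *J. Algorithms* 44 (2002).
17. M. Régnier, A limiting distribution for quicksort, *RAIRO Inform. Théor. Appl.* 23 (1989).
18. U. Rösler, A limit theorem for "Quicksort", *RAIRO Inform. Théor. Appl.* 25 (1991).
19. V. Zacharovas, On the exponential decay of the characteristic function of the quicksort distribution, arXiv:1605.04018.
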